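\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\PR}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\bd}{\boldsymbol d}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\CM}{\mathrm{CM}_n(\bd)}
\newcommand{\sC}{\mathscr C}
\newcommand{\sT}{\mathscr T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dto}{\xrightarrow{d}}
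\newcommand{\oP}{o_{\PR}}
\newcommand{\OP}{O_{\PR}}

\title{Global lower mass-bound and scaling limits\\ for uniform spanning trees of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the global lower mass-bound for the uniform spanning tree of the giant component of a supercritical configuration model, and we determine its Gromov--Hausdorff--Prokhorov scaling limit, including the normalizing constant. For degrees of finite variance, distances have order $\sqrt n$ and the limit is the Brownian continuum random tree. This covers the giant component of the Erd\H{o}s--R\'enyi graph $G(n,\lambda/n)$ for every $\lambda>1$. For power-law degrees with exponent $\tau\in(2,3)$, distances have order $n^{(\tau-2)/(\tau-1)}$ and the limit is an inhomogeneous continuum random tree. At $\tau=3$ the limit is Brownian, on the scale $\sqrt{n/\log n}$.
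\end{abstract}

\section{Introduction}
Let $T$ be a finite tree and let $a>0$. We write $aT$ for the vertex set of $T$, with the tree distance multiplied by $a$ and with the uniform probability measure. The lightest ball of radius $\varepsilon$ in this space has mass
\[
\mathfrak m(aT,\varepsilon)=\min_{u\in T}\frac{|\{v\in T: a\dist_T(u,v)\le\varepsilon\}|}{|T|}.
\]
\begin{defn}[Global lower mass-bound \cite{ALW}]
A sequence $(a_nT_n)_{n\ge1}$ of rescaled random trees satisfies the global lower mass-bound if $(\mathfrak m(a_nT_n,\varepsilon)^{-1})_{n\ge1}$ is tight for every $\varepsilon>0$.
\end{defn}
Athreya, L\"ohr and Winter \cite{ALW} showed that this property is what separates convergence of the distances between sampled points from convergence in the Gromov--Hausdorff--Prokhorov (GHP) topology. Bhamidi, Dhara, van der Hofstad and Sen \cite{BDHS} established it for critical components with heavy-tailed degrees. Their idea is to exhibit a bounded number of vertices that have mass around them and that nothing else is far from.

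We apply this idea to a different question: what does a uniform spanning tree (UST) of a supercritical sparse random graph look like? The UST is known to converge to the Brownian continuum random tree (CRT) on high-dimensional transitive graphs \cite{PR,ANS} and on dense graphs \cite{AS}. To our knowledge, no scaling limit was known for the giant component of $G(n,\lambda/n)$ or of the configuration model. These graphs are irregular, and they typically contain dangling paths of logarithmic length, so that the uniform random walk estimates of the existing theory fail. We answer the question for all supercritical degree distributions of finite variance, and for power laws with any exponent $\tau>2$.

We first describe the model and the limits. Related work is discussed in Section~\ref{sec:disc}.

\subsection{The model and the limiting trees}
Let $\bd=(d_1\ge\dots\ge d_n)$ be non-negative integers, depending on $n$, whose sum $\ell_n$ is even. The configuration model $\CM$ is the multigraph on $[n]$ obtained by attaching $d_v$ half-edges to each $v$ and matching all half-edges uniformly. We put $\vol(S)=\sum_{v\in S}d_v$ and $\|\bd\|=(\sum_vd_v^2)^{1/2}$. Let $\sC$ be the largest component. Given the graph, let $\cT_n$ be a uniformly chosen spanning tree of $\sC$.

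Let $\bth=(\theta_1\ge\theta_2\ge\dots\ge0)$ satisfy $\theta_0^2:=1-\sum_{i\ge1}\theta_i^2\ge0$, and suppose that $\theta_0>0$ or $\sum_i\theta_i=\infty$. The inhomogeneous continuum random tree $\sT_{\bth}$ of \cite{CP,AP} is built from independent Poisson processes. Each point $(x,y)$ of a process of intensity $\theta_0^2$ on $\{0<y<x\}$ gives a cut point $x$ with join point $y$. For each $i\ge1$, take a process of rate $\theta_i$ on $(0,\infty)$. Its points other than the first are cut points, and its first point is their join point. Break $[0,\infty)$ at the cut points, attach the segment following each cut point to the corresponding join point, and take the completion.

This space carries a probability measure of full support \cite[Theorem 3.1]{BR}. The distances between $k$ independent samples from that measure have the same law as those between the far ends of the first $k$ segments \cite[Corollary 8]{AP}. The tree $\sT_{\boldsymbol0}$ is the Brownian CRT \cite{Ald91}.

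\subsection{Main results}
Throughout, $c,C>0$ are constants that do not depend on $n$, and whp means with probability tending to one. Let $D_n$ be the degree of a uniformly chosen vertex.

\begin{assumption}[Supercritical degrees]\label{a1}
$D_n\dto D$, $\E D_n\to\E D\in(0,\infty)$, and $\nu:=\E[D(D-1)]/\E D\in(1,\infty]$.
\end{assumption}

\begin{assumption}[Large degrees]\label{a2}
There are $\delta\in(0,1/4)$ and $c_0>0$ such that, for large $n$, $\|\bd\|\le n^{1-2\delta}$ and one of the following holds.
\begin{itemize}
\item[(L)] $d_1=o(\|\bd\|)$ and $\sum_vd_v^2\,\mathbf 1\{d_v\le n^{-\delta}\|\bd\|\}\ge c_0\|\bd\|^2$. In this case we put $\bth=\boldsymbol0$.
\item[(H)] $d_i/\|\bd\|\to\theta_i$ for each $i$, where $\sum_{i\ge1}\theta_i^2=1$, and $\sum_{i\le J}d_i\ge c_0J^\delta\|\bd\|$ for $1\le J\le n^\delta$.
\end{itemize}
\end{assumption}

\begin{remark}\label{rem}
If $\E D_n^2\to\E D^2<\infty$, then (L) holds by uniform integrability. Next, let $F$ be a distribution function on the non-negative integers with $1-F(x)\sim cx^{-(\tau-1)}$, and let $d_i=[1-F]^{-1}(i/n)$, adding one to $d_1$ if parity requires it. For $\tau>3$ the second moment converges. For $\tau=3$ we have $\|\bd\|^2\sim c'n\log n$, and the indices $i\ge\sqrt n$ contribute asymptotically half of this, so (L) holds. For $\tau\in(2,3)$, (H) holds with $\theta_i$ proportional to $i^{-1/(\tau-1)}$.
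\end{remark}

We now define the normalization. Let $D^*$ and $D_n^*$ be the size-biased versions of $D$ and $D_n$. Consider a Galton--Watson tree with offspring law $D^*-1$, and let $\xi<1$ be its extinction probability. Give its root an additional neighbor. Let $\gamma$ be the probability, given the tree, that simple random walk from the root never visits this neighbor. With $\gamma_1,\gamma_2,\dots$ independent copies of $\gamma$, and with $0/0=0$, define
\begin{equation}\label{eq:const}
\Gamma(k)=\E\bigg[\frac{\sum_{i,j,l\in[k]\text{ distinct}}\gamma_i\gamma_j\gamma_l}{\gamma_1+\dots+\gamma_k}\bigg],\qquad
\varkappa=\frac{\E D}{2}(1-\xi^2)-\big(1-\E[\xi^D]\big),
\end{equation}
where the sum is over ordered triples, and put
\[
\beta_n=\frac1{2\varkappa n}\Big(\sum_{v\in[n]}\Gamma(d_v)\Big)^{1/2}.
\]
Here $\varkappa n$ is the asymptotic number of surplus edges of $\sC$, and $\varkappa>0$ by \eqref{eq:foster} below. Supercritical Galton--Watson trees are transient on survival \cite{LP}, so $\Gamma(k)>0$ for $k\ge3$. Also $\Gamma(k)/k^2\to(\E\gamma)^2$ by the law of large numbers. Since $\PR(D\ge3)>0$, it follows that $\beta_n\asymp\|\bd\|/n$.

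\begin{theorem}[Global lower mass-bound for the UST]\label{thm:glm}
Under Assumptions~\ref{a1} and~\ref{a2}, $(\beta_n\cT_n)_{n\ge1}$ satisfies the global lower mass-bound.
\end{theorem}

\begin{theorem}[GHP scaling limit]\label{thm:ghp}
Under Assumptions~\ref{a1} and~\ref{a2}, $\beta_n\cT_n\dto\sT_{\bth}$ in the GHP topology. Moreover, the conditional law of $\beta_n\cT_n$ given the graph converges in probability to the law of $\sT_{\bth}$.
\end{theorem}

\begin{corollary}[Simple graphs and Erd\H{o}s--R\'enyi graphs]\label{cor:er}
Suppose that Assumption~\ref{a1} holds and $\E D_n^2\to\E D^2<\infty$. Then
\begin{equation}\label{eq:er}
\frac{\sqrt{\E\Gamma(D)}}{2\varkappa\sqrt n}\,\cT_n\dto\sT_{\boldsymbol0}
\end{equation}
in the GHP topology, both for $\CM$ and for the uniform simple graph with degrees $\bd$. For every $\lambda>1$, \eqref{eq:er} also holds for the UST of the giant component of $G(n,\lambda/n)$, with $D\sim\mathrm{Poisson}(\lambda)$.
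\end{corollary}
For the random $r$-regular graph with $r\ge3$, one has $\gamma=(r-2)/(r-1)$, and the factor in \eqref{eq:er} is $\sqrt{(r-2)/((r-1)n)}$.

\begin{corollary}[Diameter for power-law degrees]\label{cor:diam}
For the power-law degrees of Remark~\ref{rem}, with $\nu>1$, the ratio $\operatorname{diam}(\cT_n)/a_n$ converges in distribution to a positive and finite random variable, where
\[
a_n=\sqrt n\ \ (\tau>3),\qquad a_n=\sqrt{n/\log n}\ \ (\tau=3),\qquad a_n=n^{(\tau-2)/(\tau-1)}\ \ (2<\tau<3).
\]
\end{corollary}

\subsection{Discussion}\label{sec:disc}
\paragraph*{Scaling limits of uniform spanning trees.}
Peres and Revelle \cite{PR} proved convergence of sampled distances on high-dimensional vertex-transitive graphs, and Schweinsberg \cite{Sch} treated the four-dimensional torus. Archer, Nachmias and Shalev \cite{ANS} strengthened the result of \cite{PR} to GHP convergence by proving the lower mass-bound. Archer and Shalev \cite{AS} handled dense graphs converging to a connected graphon. In all these cases the limit is Brownian. For $\tau\in(2,3)$ our limit has branch points of infinite degree, and its Minkowski dimension is $(\tau-1)/(\tau-2)$ by \cite[Theorem 3.4]{BR}.

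For prescribed degrees, the closest result is due to Addario-Berry and Barrett \cite{AB}. They choose the \emph{pair} consisting of a graph and a spanning tree uniformly, and obtain the Brownian CRT under a finite variance assumption. This biases the graph by its number of spanning trees, which permits an exact combinatorial construction. It does not describe the UST of a typical graph with the given degrees.

\paragraph*{Maximal distances.}
Aldous \cite{Ald90} and Chung, Horn and Lu \cite{CHL} gave spectral bounds for the diameter of the UST that lose logarithmic factors. Michaeli, Nachmias and Shalev \cite{MNS} obtained the order $\sqrt n$ for rapidly mixing graphs with comparable degrees and uniformly controlled return probabilities. Makowiec, Salvi and Sun \cite{MSS} obtained $n^{1/2+o(1)}$ for bounded-degree expanders with random edge weights. In our setting Theorem~\ref{thm:ghp} gives both the exact order of the diameter and its limit law. We do not treat the intermediate case $0<\sum_{i\ge1}\theta_i^2<1$, nor uniform simple graphs with infinite variance.

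\paragraph*{Proof ideas.}
As in \cite{BDHS}, we show that finitely many anchors have mass nearby, and then use a union bound over scales to show that every vertex is close to an anchor. Our anchors are sampled vertices. An exchangeability argument reduces the second step to one estimate: in a spanning forest generated by killed random walks, $k$ samples meet far fewer than $k$ trees. In case (H) this is due to the hubs, again as in \cite{BDHS}, because a walk quickly finds one of the $J$ vertices of largest degree. In case (L) it is due to a birthday effect. The spectral gap of $\sC$ enters only through negligible errors, which is why no logarithm is lost.

To identify the limit, we couple the random walk with one that occasionally jumps to a stationary vertex. The resulting forest has an exact description through the birthday trees of Camarri and Pitman \cite{CP}. Killing, mixing intervals and local cut times were used for USTs in \cite{PR,Sch}. Treating mesoscopic pieces as single vertices is familiar from critical random graphs \cite{BBSW}, and chaining along growing subtrees goes back to \cite{Ald91}.

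\paragraph*{Organization of this paper.}
Section~\ref{sec:main} states the key propositions and derives the main results from them. Section~\ref{sec:fd} treats distances between sampled vertices. Section~\ref{sec:height} bounds the distance from any vertex to the sampled subtree. Section~\ref{sec:cm} verifies the required estimates for $\CM$, using two lemmas proved in the appendices.

\section{Proof of the global lower mass-bound}\label{sec:main}
Write $\PR_G$ and $\E_G$ for probability and expectation given the graph. Let $\mu$ be the uniform measure on $\sC$. Let $U_1,U_2,\dots$ be independent samples from $\mu$, independent of $\cT_n$, and let $S_k$ be the subtree of $\cT_n$ spanned by $U_1,\dots,U_k$.

Section~\ref{sec:forests} lists three properties (G1)--(G3) of a deterministic sequence of graphs whose degrees satisfy Assumptions~\ref{a1} and~\ref{a2}. We call a sequence with these properties \emph{good}.

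\begin{proposition}\label{prop:fd}
For a good sequence and each $k$, the matrix $(\beta_n\dist_{\cT_n}(U_i,U_j))_{i,j\le k}$ converges in distribution to the matrix of distances between $k$ independent samples from $\sT_{\bth}$.
\end{proposition}

\begin{proposition}\label{prop:height}
For a good sequence and each $\varepsilon>0$,
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\PR_G\Big(\max_{v\in\sC}\beta_n\dist_{\cT_n}(v,S_k)>\varepsilon\Big)=0.
\]
\end{proposition}

\begin{proposition}\label{prop:good}
Under Assumptions~\ref{a1} and~\ref{a2}, the bounds in {\rm(G1)--(G3)} hold whp for $\CM$, and the limits in {\rm(G2)} hold in probability. Hence every subsequence has a further subsequence along which the graphs are almost surely good.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:glm} and~\ref{thm:ghp}]
By Proposition~\ref{prop:good} it suffices to prove both statements for a good deterministic sequence. We measure distances in $\beta_n\cT_n$ and fix $\varepsilon,\eta>0$. By Proposition~\ref{prop:height}, we can choose $k$ so that, for large $n$, all vertices are within $\varepsilon$ of $S_k$ with probability at least $1-\eta$.

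In $\sT_{\bth}$, the span of $k$ samples is compact and an infinite sample is dense. So there is $k'\ge k$ such that, with probability greater than $1-\eta$, every point of this span is at distance less than $\varepsilon$ from one of the first $k'$ samples. For trees this is an open condition on the distance matrix of the samples, so Proposition~\ref{prop:fd} transfers it to $\beta_n\cT_n$. Thus, for large $n$, with probability at least $1-2\eta$,
\[
\mathfrak m(\beta_n\cT_n,3\varepsilon)\ge\min_{i\le k'}\mu(B(U_i,\varepsilon)).
\]
For any $K$ and $b>0$,
\[
\PR_G\big(\mu(B(U_1,\varepsilon))<b\big)\le\PR_G\big(U_2,\dots,U_K\notin B(U_1,\varepsilon)\big)+Kb.
\]
By Proposition~\ref{prop:fd}, we can choose $K$ and then $b$ so that the right side is at most $\eta/k'$ for large $n$. Then $\PR_G(\mathfrak m(\beta_n\cT_n,3\varepsilon)<b)\le3\eta$, which proves Theorem~\ref{thm:glm}.

The space $\sT_{\bth}$ is compact by \cite[Theorem 3.3]{BR}, since Assumption~\ref{a2} makes $\theta_0^2t+\sum_i\theta_i(1-\e^{-t\theta_i})$ grow at least like a power of $t$. Convergence of all sampled distance matrices, the global lower mass-bound, and full support of the limiting measure together imply GHP convergence; see \cite[Theorem 6.1]{ALW}, and \cite[Section 6]{ANS} for random spaces. This proves Theorem~\ref{thm:ghp}.
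\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:er} and~\ref{cor:diam}]
If the second moment converges, then $n^{-1}\sum_v\Gamma(d_v)\to\E\Gamma(D)$, and $\CM$ is simple with probability bounded away from zero \cite{Jan}. So Proposition~\ref{prop:good} survives conditioning on simplicity. Given its degrees, $G(n,\lambda/n)$ is a uniform simple graph. Its empirical degree distribution converges in probability to $\mathrm{Poisson}(\lambda)$, together with the second moment. Passing to almost surely convergent subsequences gives Corollary~\ref{cor:er}. Corollary~\ref{cor:diam} follows from Remark~\ref{rem} and the GHP continuity of the diameter.
\end{proof}

\section{Distances between sampled vertices}\label{sec:fd}
\subsection{Rooted spanning forests}\label{sec:forests}
Let $P$ be the transition matrix of the random walk on $\sC$ that holds with probability $1/2$ and otherwise follows a uniform half-edge. Its stationary law is $\pi_v=d_v/\vol(\sC)$. Write $H_A$ for the hitting time of $A$, and set
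\[
\sigma=\|\bd\|/\ell_n,\qquad q=\sigma^{1/4},\qquad m=\lceil\log^4n\rceil .
\]
Then $\sigma\asymp\beta_n$ and $n^{-1/2}\le\sigma\le Cn^{-2\delta}$. A walk \emph{killed at rate $r$} dies with probability $r$ before each step. We denote its number of steps by $\zeta$, and its chronological loop erasure by $\LE$.

Wilson's algorithm \cite{Wil} runs a walk from each vertex in turn, until the walk dies or hits the vertices retained so far, and retains the loop erasure. For any finite Markov chain with killing, the output is a rooted spanning forest whose law does not depend on the order of the vertices. The probability of a forest is proportional to the product of the transition probabilities along its edges and the killing probabilities at its roots. Let $\cF_r$ be this forest for the walk killed at rate $r$. Let $\cF_r^A$ be the forest obtained when the vertices of $A$ are made roots from the start. With no killing and a single initial root, the output is $\cT_n$.

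Identifying vertices of a network makes its weighted UST stochastically smaller (\cite{FM}; see \cite[Chapters 4 and 10]{LP}). The forest $\cF_r$ comes from the weighted UST of $\sC$ with a cemetery vertex added. Given its roots, it is the UST of $\sC$ with these roots identified. Hence there are couplings in which
\begin{equation}\label{eq:dom}
\cF_r^A\subset\cF_r\subset\cT_n .
\end{equation}

We call the trees of $\cF_q$ \emph{blobs}. Let $x_1\ge x_2\ge\dots$ be their $\pi$-masses, and let $s=(\sum_ix_i^2)^{1/2}$. Let $L$ be the expected number of vertices of $\LE(Z)$, where $Z$ starts from $\pi$ and is killed at rate $q$. A sequence of graphs is \emph{good} if the following hold, the bounds being required for large $n$.
\begin{itemize}
\item[(G1)] $|\sC|\ge cn$, and $|P^m(u,v)/\pi_v-1|\le n^{-2}$ for all $u,v\in\sC$.
\item[(G2)] $L\asymp1/q$. In $\PR_G$-probability, $s/(\beta_nL)\to1$ and $x_i/s\to\theta_i$ for each $i$.
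\item[(G3)] In case (H), $\max_{v\in\sC}\E_vH_{[J]}\le C/(\sigma J^{\delta})$ for $1\le J\le n^{\delta/2}$.

In case (L), with $\PR_G$-probability at least $1-Cn^{-\delta/2}$, there are disjoint vertex sets, each contained in a blob, whose $\pi$-masses $\sigma z_i/q$ satisfy $\sum_iz_i^2\ge c$ and $\max_iz_i\le n^{-\delta/8}$.
\end{itemize}
Until the end of Section~\ref{sec:height} we fix a good sequence and drop the subscript $G$. By (G1), $\mu\le C\pi$ and $\sum_v\pi_v^2\le C\sigma^2$.

\subsection{Coupling with a birthday tree}
Let $\sigma^{1/100}\le Q\le\sigma^{-1/100}$ and $p=Q\sigma/q$. Consider the chain that makes a $P$-step with probability $1-q$, jumps to an independent $\pi$-sample with probability $q(1-p)$, and dies with probability $qp=Q\sigma$. Let $\widehat\cF_Q$ be the forest that Wilson's algorithm produces for this chain. We distinguish jumps from $P$-steps, and call the edges that come from jumps \emph{links}. Each link has length one.

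The \emph{$x$-tree} is the random rooted tree on the set of blobs with law $\prod_ix_i^{c_i}$, where $c_i$ is the number of children of $i$. Cayley's formula says that the sum of $\prod_iy_i^{c_i}$ over rooted trees on $[N]$ is $(\sum_iy_i)^{N-1}$, so this is a probability law.

\begin{lemma}\label{lem:two}
The forest $\widehat\cF_Q$ can be generated as follows. Sample $\cF_q$, and then an $x$-tree on its blobs. Link the root of each non-root blob to an independent vertex of its parent blob, chosen proportionally to $\pi$. Finally, delete each link independently with probability $p$.
\end{lemma}
\begin{proof}
Fix the rooted forest $F$ formed by the $P$-steps, and suppose that it has $N$ trees. The weight of a configuration is the weight of $F$ under killing at rate $q$, multiplied by $p$ for each root without a link and by $(1-p)\pi_v$ for each link to $v$. Sum over the endpoints of the links within the trees of $F$. A rooted forest on $[N]$ with $r$ components then receives the factor $p^r(1-p)^{N-r}\prod_ix_i^{c_i}$.

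On the other hand, deleting each edge of the $x$-tree with probability $p$ produces this forest with probability $p^{r-1}(1-p)^{N-r}\prod_ix_i^{c_i}$. Indeed, by Cayley's formula, the ways of joining its $r$ components into one rooted tree have total weight one. The two expressions differ by the factor $p$, which does not depend on $F$. The lemma follows.
\end{proof}

Given $\cF_q$, let $V_0,V_1,\dots$ be independent $\pi$-samples, and let $Y_j$ be the blob of $V_j$. Let $R_1<R_2<\dots$ be the \emph{repeats}, that is, the indices $j$ with $Y_j\in\{Y_0,\dots,Y_{j-1}\}$. For every other $j\ge1$, make $Y_j$ a child of $Y_{j-1}$.

\begin{fact}[Camarri and Pitman \cite{CP}]\label{fact}
The resulting tree is an $x$-tree. The blobs $Y_{R_1-1},Y_{R_2-1},\dots$ are independent with law $x$, and independent of the tree. If $x_1\to0$ and $x_i/s\to\theta_i$ for each $i$, then for each $k$ the variable $sR_k$ converges in distribution, and $s$ times the distance matrix of $(Y_{R_i-1})_{i\le k}$ converges in distribution to the distance matrix of $k$ samples from $\sT_{\bth}$.
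\end{fact}

For every non-repeat $j\ge1$, link the root of $Y_j$ to $V_{j-1}$. Call the resulting tree $\widehat\cT$, and put $\widehat U_i=V_{R_i-1}$. Each $V_j$ is used exactly once, either as the endpoint of a link or as some $\widehat U_i$. So $\widehat\cT$ is the tree of Lemma~\ref{lem:two} before the deletions, and the $\widehat U_i$ are $\pi$-samples independent of it and of each other. The span of $\widehat U_1,\dots,\widehat U_k$ contains at most $R_k$ links.

\begin{lemma}\label{lem:couple}
Let $k\le\sigma^{-1/100}$ and let $n$ be large. One can couple $(\cF_{Q\sigma},U_1,\dots,U_k)$ with $(\widehat\cF_Q,\widehat U_1,\dots,\widehat U_k)$ so that the following holds with probability at least $1-\sigma^{1/20}$. For all $i,j$, the vertices $U_i,U_j$ are connected if and only if $\widehat U_i,\widehat U_j$ are, and in that case the two distances differ by at most $\sigma^{-19/20}$.
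\end{lemma}
\begin{proof}
\emph{Cut times.} Call $t$ a cut time of an unkilled walk $X$ if $X[(t-m)^+,t]$ and $X[t+1,t+m]$ are disjoint. We bound their density by a last intersection argument, as in \cite{Law}. Let $\phi(v)$ be the probability that two independent walks $X,X'$ from $v$ satisfy $X[0,m]\cap X'[1,m]=\varnothing$. Now start both from the same $\pi$-sample, so that together they form a stationary two-sided walk. By (G1), with probability at least $1-Cm^2\sigma^2\ge1/2$, every coincidence $X_i=X'_j$ with $i,j\le2m$ has $i+j<m$. On this event, choose such a coincidence with $j$ maximal. Then $X[i,i+m]\cap X'[j+1,j+m]=\varnothing$. By the Markov property,
\[
\frac12\le\sum_{i+j<m}\sum_v\PR(X_i=X'_j=v)\phi(v)\le m^2\sum_v\pi_v\phi(v).
\]
By reversibility, the last sum is the probability that a given $t\ge m$ is a cut time of a stationary walk. So, by (G1), any $t\ge2m$ is a cut time with probability at least $1/(4m^2)$, given the walk up to time $t-2m$. Put $w=m^5$. Trying times $3m$ apart, we see that a given interval of length $w$ contains no cut time with probability at most $\e^{-cm^2}$.

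\emph{The coupling.} Let $X^1,\dots,X^k$ be independent unkilled walks from $U_1,\dots,U_k$. Give each an independent schedule, which begins with a \emph{bridge}, meaning an interval of $m$ steps. At every moment when no bridge is in progress, the schedule stops with probability $qp$, starts a new bridge with probability $q(1-p)$, and otherwise makes one ordinary step. Let $B$ be the total number of bridges, and $T$ the total number of times used by the $k$ schedules. Then
\[
\E B=k/p,\qquad \E B^2\le2k^2/p^2,\qquad \E T^2\le Ck^2/(pq)^2 .
\]
If we also stopped with probability $qp$ before each step of a bridge, the walks would be killed at rate exactly $Q\sigma$. This makes a difference with probability at most $kmq$.

Obtain $\widehat X^i$ from the stopped walk $X^i$ by deleting its initial entry and the interior entries of its bridges. By (G1), the $\widehat X^i$ are jointly within total variation distance $kn^{-2}/p$ of independent copies of the jumping chain started from $\pi$. It remains to compare the outputs of Wilson's algorithm for the inputs $(X^i)$ and $(\widehat X^i)$.

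\emph{Bridges are isolated.} Split the time axis of each $X^i$ into \emph{cells} by cutting just after every cut time. Call a cell \emph{marked} if it meets a bridge. Except with probability $\e^{-cm^2}\E T$, all cells in use have length at most $w$. Marked cells then lie in the set of times within $w$ of a bridge. This set has at most $3wB$ elements and is determined by the schedules.

If $i\ne j$, or if $|t-t'|\ge m$, then $\PR(X^i_t=X^j_{t'})\le C\sigma^2$. So the probability of such a coincidence between two times in use, one of them within $w$ of a bridge, is at most
\[
C\sigma^2w\,\E[BT]\le Cwk^2q/Q^2 .
\]
Two times of one walk that are less than $m$ apart and lie in different cells carry different vertices, by the definition of a cut time. Adding the errors, and applying Markov's inequality to $B$, we find that with probability $1-o(\sigma^{1/20})$ no vertex of a marked cell occurs in any other cell of any walk, and $3wB\le\sigma^{-19/20}$.

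\emph{Comparing the outputs.} Work on this event, and let Wilson's algorithm read its input one entry at a time. The entries of a marked cell meet neither the earlier branches nor the part of the current path built before the cell. So reading the cell only appends some of its own vertices to the current path, and no later entry meets those vertices. The two inputs differ only inside marked cells. By induction, the two runs agree at every stage once the vertices of marked cells are suppressed. In particular, corresponding walks either both die, or both attach at the same vertex. Corresponding paths therefore contain the same unmarked vertices, and their lengths differ by at most $3wB$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fd}}
Let $h(v)$ be the number of vertices on the path from $v$ to its root in $\cF_q$. Put $h_*=\max_vh(v)$ and $\bar h=\sum_v\pi_vh(v)$. By Wilson's algorithm, $h(v)$ is stochastically at most $\zeta+1$, so $h_*=\OP(q^{-1}\log n)$. Also $\E\bar h=L$. Two independent walks from $\pi$, killed at rate $q$, meet with probability at most $C\sigma^2/q^2$. If they do not meet, the algorithm retains both loop erasures. By Cauchy--Schwarz,
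\[
\E\bar h^2\le L^2+\E\big[(\zeta_1+\zeta_2+2)^2;\text{ the walks meet}\big]\le L^2+Cq^{-2}\sigma/q .
\]
Thus $\bar h/L\to1$ in probability.

Follow the path in $\widehat\cT$ from $V_j$ towards the root. If $j\ge1$ is not a repeat, it reaches $V_{j-1}$ after $h(V_j)$ edges, exactly one of which is a link. If $j$ is a repeat of a blob first seen at index $j'\ge1$, the same holds with $V_{j'-1}$ in place of $V_{j-1}$. Let $\Delta_{ab}$ be the number of links between $\widehat U_a$ and $\widehat U_b$, for $a,b\le k$. Up to an error $2h_*$ from the blob where their two paths merge, their distance is the sum of $h(V_j)$ over $\Delta_{ab}$ indices, which form at most $2k$ intervals in $[0,R_k)$. Therefore
\[
\big|\dist_{\widehat\cT}(\widehat U_a,\widehat U_b)-\bar h\Delta_{ab}\big|\le2h_*+4k\max_{t\le R_k}\Big|\sum_{j<t}(h(V_j)-\bar h)\Big| .
\]
By (G2), $s\asymp\sigma/q$ whp, and Fact~\ref{fact} applies conditionally on $\cF_q$. Hence $R_k=\OP(1/s)$. By Kolmogorov's maximal inequality, the right side is $\OP(h_*/\sqrt s)=\oP(1/\sigma)$. Since $\beta_n\bar h/s\to1$, Fact~\ref{fact} shows that $(\beta_n\dist_{\widehat\cT}(\widehat U_a,\widehat U_b))_{a,b\le k}$ has the required limit.

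Now fix $Q>0$. The probability that a link in the span of $\widehat U_1,\dots,\widehat U_k$ is deleted in $\widehat\cF_Q$ is at most $\E[1\wedge pR_k]$. As $p=Q\sigma/q$, the upper limit of this quantity in $n$ tends to zero with $Q$. When no such link is deleted, Lemma~\ref{lem:couple} shows that whp $U_1,\dots,U_k$ lie in one tree of $\cF_{Q\sigma}$, with the same distances up to $o(1/\sigma)$. By \eqref{eq:dom} these are also their distances in $\cT_n$. Let $n\to\infty$ and then $Q\to0$. \qed

\section{Height above the sampled subtree}\label{sec:height}
We first show that the samples meet few trees of a forest. We deduce that $S_k$ is easy for a random walk to find, and then sum the resulting distance bounds over dyadic values of $k$.

\subsection{The number of trees met by a sample}
Let $N(k,Q)$ be the number of trees of $\cF_{Q\sigma}$ that contain at least one of $U_1,\dots,U_k$.

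\begin{lemma}\label{lem:few}
For large $n$ and all $1\le Q\le k\le n^{\delta/100}$, we have $\E N(k,Q)\le CQk^{1-\delta/2}$.
\end{lemma}
\begin{proof}
In case (H), let $J=\lceil\sqrt k\rceil$ and begin Wilson's algorithm with the hubs $[J]\cap\sC$. They create at most $J$ trees. The walk from $U_i$ can create another tree only if it dies before reaching $[J]$. By (G3),
\[
\E N(k,Q)\le J+kQ\sigma\max_v\E_vH_{[J]}\le J+CkQJ^{-\delta},
\]
which is the required bound.

In case (L), Lemma~\ref{lem:couple} lets us count in $\widehat\cF_Q$ instead, at a cost of at most $k\sigma^{1/20}\le1$. We may also assume the event in (G3), at a cost of at most $Ckn^{-\delta/2}\le1$. Given $\cF_q$, the expected count is at most $1+p\,\E[R_k\mid\cF_q]$.

Let $t=C_1\sqrt k\,q/\sigma$, and draw a $\mathrm{Poisson}(t)$ number of $\pi$-samples. The sets in (G3) receive independent Poisson numbers of samples, with means $C_1\sqrt k\,z_i\le1$. The number of sets receiving at least two is a sum of independent indicators. Its mean is at least $C_1^2k\sum_iz_i^2/6\ge8k$, if $C_1$ is large. Each such set accounts for a different repeat. By Chebyshev's inequality, $\lceil2t\rceil$ samples thus contain at least $k$ repeats with probability at least $1/2$. Using independent groups of samples, we get $\E[R_k\mid\cF_q]\le2\lceil2t\rceil$. Hence $\E N(k,Q)\le CQ\sqrt k$.
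\end{proof}

Call a set $A\subset\sC$ \emph{$Q$-visible} if a walk started from $\mu$ and killed at rate $Q\sigma$ hits $A$ with probability at least $1/2$.

\begin{lemma}\label{lem:visible}
$\PR(S_k\text{ is not $Q$-visible})\le4\,\E N(k+1,Q)/(k+1)$.
\end{lemma}
\begin{proof}
In $\cF_{Q\sigma}$, define the span of a collection of vertices to be the union of these vertices and of all forest paths between them. Let $S_k'$ be the span of $U_1,\dots,U_k$. By \eqref{eq:dom} we may assume that $S_k'\subset S_k$, so it suffices to treat $S'_k$.

For $i\le k+1$, follow the path from $U_i$ to its root. Call $i$ \emph{ordinary} if this path meets the union of the root paths of the other $k$ samples, and first does so at a vertex of their span. Otherwise call $i$ \emph{exceptional}.

Each tree contains at most two exceptional indices. To see this, suppose that it contains at least three samples, and let $z$ be their most recent common ancestor. If $i$ is exceptional, then the other samples in this tree all descend from a single child of $z$, while $U_i$ does not descend from that child. This can hold for only one $i$. By exchangeability,
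\[
\PR(k+1\text{ is exceptional})\le2\,\E N(k+1,Q)/(k+1).
\]
Now run Wilson's algorithm from $U_1,\dots,U_{k+1}$ in this order. The first $k$ walks determine $S_k'$. If the last walk misses $S_k'$, then $k+1$ is exceptional. When $S_k'$ is not $Q$-visible, this has conditional probability at least $1/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:height}}
Let $1\le Q\le n^{\delta/100}$ and let $A$ be $Q$-visible. An unkilled walk from $\mu$ hits $A$ within $2/(Q\sigma)$ steps with probability at least $1/2-\e^{-2}$. Since $P^m(v,\cdot)\ge c\mu$ and $m\le1/(Q\sigma)$, the Markov property gives
\begin{equation}\label{eq:tail}
\max_{v\in\sC}\PR_v\big(H_A>u/(Q\sigma)\big)\le C\e^{-cu},\qquad u>0.
\end{equation}
Put $Q_j=2^{j\delta/4}$, and let $j_1$ be the largest integer with $2^{j_1}+1\le n^{\delta/100}$. By Lemmas~\ref{lem:few} and~\ref{lem:visible}, for $j\le j_1$ the set $S_{2^j}$ is $Q_j$-visible except with probability $C2^{-j\delta/4}$.

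Generate $\cT_n$ by Wilson's algorithm rooted at $U_1$. Given $S_{2^j}$, the distance from any vertex to $S_{2^j}$ is stochastically at most the hitting time of $S_{2^j}$ from that vertex. Suppose that $S_{2^j}$ is $Q_j$-visible. Apply \eqref{eq:tail} and a union bound to the next $2^j$ samples. For a large constant $C_1$, all of $S_{2^{j+1}}$ is then within $C_1j/(Q_j\sigma)$ of $S_{2^j}$, except with probability $2^{-j}$. For $j=j_1$ we take the union bound over all vertices instead. Whp they are all within $C_1\log n/(Q_{j_1}\sigma)$ of $S_{2^{j_1}}$.

Consequently, for fixed $j_0$, with probability at least $1-C2^{-j_0\delta/4}-o(1)$,
\[
\sigma\max_{v\in\sC}\dist_{\cT_n}(v,S_{2^{j_0}})\le C_1\sum_{j\ge j_0}j2^{-j\delta/4}+\frac{C_1\log n}{Q_{j_1}} .
\]
The last term tends to zero, since $Q_{j_1}$ grows like a power of $n$. Let $j_0\to\infty$ and recall that $\beta_n\asymp\sigma$. \qed

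\section{Verification of the estimates: Proof of Proposition~\ref{prop:good}}\label{sec:cm}
Under Assumption~\ref{a1}, the giant component theorem \cite[Theorem 4.9]{vdH} gives, in probability,
\begin{equation}\label{eq:giant}
|\sC|/n\to1-\E[\xi^D],\qquad \vol(\sC)/\ell_n\to1-\xi^2,
\end{equation}
and the largest volume of any other component is $\oP(n)$. Together with the next lemma, proved in Appendix~\ref{app:exp}, this gives (G1).

\begin{lemma}\label{lem:exp}
Whp every component other than $\sC$ has volume at most $C\log n$, and $P$ has spectral gap at least $c/\log^2n$.
\end{lemma}

For (G2), it suffices to prove that $x_i/s\to\theta_i$ and
\begin{equation}\label{eq:goal}
L=(1+\oP(1))\frac{\varkappa n}{q\vol(\sC)},\qquad s^2=(1+\oP(1))\frac{\sum_v\Gamma(d_v)}{4q^2\vol(\sC)^2}.
\end{equation}
In this section walks are killed at rate $q$ and may start in any component. The law $\PR$ also averages over the graph. Put $\bar\pi_v=d_v/\ell_n$, so that $\pi\le C\bar\pi$ whp.

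\subsection{Coupling with branching processes}
Consider at most six independent walks from prescribed vertices. Reveal the partner of a half-edge only when a walk first uses it. To do so, draw uniformly from all $\ell_n$ half-edges, and draw again if the result is unavailable. The $t$-th draw belongs to a vertex already seen with probability at most $(t+6)d_1/\ell_n\le(t+6)\sigma$.

Therefore, except with probability $O(\sigma/q^2)=O(\sigma^{1/2})$, the walks agree with walks on independent trees, one for each distinct starting vertex $v$. In such a tree the root has $d_v$ children, and the other vertices have offspring law $D_n^*-1$. We call this the \emph{tree coupling}.

The same exploration shows, for $j\le3$ and distinct $v_1,\dots,v_j$, that
\begin{equation}\label{eq:range}
\PR(Z\text{ visits }v_1,\dots,v_j)\le\E\prod_{i\le j}4(\zeta+1)\bar\pi_{v_i}\le C\prod_{i\le j}\frac{\bar\pi_{v_i}}q .
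\end{equation}
Here $Z$ starts from $\bar\pi$, or from a fixed vertex other than the $v_i$. Indeed, if $\zeta+1\le\ell_n/4$, each step discovers a given new vertex $v$ with conditional probability at most $2\bar\pi_v$. Otherwise the first bound is trivial.

In a tree whose root has $k$ children, let $\gamma_i^{(n)}$ be the probability, given the tree, that a walk from the $i$-th child dies before reaching the root. These variables are independent and identically distributed. Appendix~\ref{app:esc} proves the following.

\begin{lemma}\label{lem:esc}
$\gamma_1^{(n)}\dto\gamma$.
\end{lemma}

We also use a consequence of reversibility. For $v\in S\subset\sC$ and $Z$ started from $\pi$, summing over the entrance time gives
\begin{equation}\label{eq:rev}
\PR_G(Z\text{ first enters $S$ at }v)=\frac{\pi_v}q\,\PR_G\big(Z[1,\zeta]\cap S=\varnothing\mid Z_0=v\big).
\end{equation}
Let $e(v)$ be the probability, given the graph, that a walk from $v$ is not at $v$ at any of the times $1,\dots,\zeta$.

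\subsection{The length of the loop erasure}
Let $Z$ start from $\pi$. Let $\rho_t$ be the length of $Z[0,t]$ after holding steps are removed and backtracks are cancelled repeatedly. The next increment has conditional mean $\frac12(1-2/d_{Z_t})$ if $\rho_t>0$, and $\frac12$ if $\rho_t=0$. In the latter case $Z_t=Z_0$. By (G1), the expected number of such times is at most $m+C\sigma^2/q=o(1/q)$. By stationarity and \eqref{eq:giant},
\[
q\,\E_G\rho_\zeta=\frac12\Big(1-\frac{2|\sC|}{\vol(\sC)}\Big)+\oP(1)=\frac{\varkappa n}{\vol(\sC)}+\oP(1).
\]
When the tree coupling succeeds, $|\LE(Z)|=\rho_\zeta+1$. Both sides are always at most $\zeta+1$, so Cauchy--Schwarz gives $q|L-\E_G\rho_\zeta|=\oP(1)$. This proves the first part of \eqref{eq:goal}.

\subsection{Blob masses in case (L)}
Let $A$ be either $\varnothing$ or $A_\delta=\{v:d_v>n^{-\delta}\|\bd\|\}$. Let $(x_i^A)$ be the masses of the trees of $\cF_q^{A\cap\sC}$ whose root is not in $A$. We call these trees \emph{free}. To compute moments, run Wilson's algorithm with independent walks $Z^1,Z^2,\dots$ from $\pi$.

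\emph{The sum of squares.} The quantity $\kappa_A=\E_G\sum_i(x_i^A)^2$ is the probability that $Z^1$ avoids $A$ and that $Z^2$ hits $\LE(Z^1)$ before $A$. Decompose according to the vertex $v$ at which $Z^2$ enters $\LE(Z^1)$. Apply \eqref{eq:rev} to $Z^2$, and split $Z^1$ at its last visit to $v$. This gives
\begin{equation}\label{eq:kappa}
\kappa_A=q^{-2}\sum_{v\in\sC\setminus A}\pi_v^2\chi_A(v).
\end{equation}
Here $\chi_A(v)$ is the $\PR_G$-probability that three independent walks $Z^-,Z^+,Z^\circ$ from $v$ have the following properties: all three avoid $A$; $Z^+$ does not return to $v$; the loop erasure of the reversal of $Z^-$ followed by $Z^+$ contains $v$; and $Z^\circ$ avoids this loop erasure at all positive times.

Since $\bar\pi(A_\delta)\le n^\delta\sigma$, \eqref{eq:range} gives $\E|\chi_A(v)-\chi_\varnothing(v)|\le Cn^\delta\sigma/q=o(1)$ for $v\notin A$.

We next evaluate $\chi_\varnothing$ at the root of a tree with $k\ge1$ branches. A walk steps into branch $i$ and never returns with probability $e_i=(1-q)\gamma_i^{(n)}/(2k)$. It ends in branch $i$ with probability $e_i/(q+\sum_je_j)$. Outcomes in which one of the three walks ends at the root contribute $O(q)$. Otherwise, since loop erasures in a tree are geodesics, the event says that $Z^+$ and $Z^\circ$ do not return and that the three walks end in different branches. Its probability is thus
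\[
\frac{\sum_{i,j,l\text{ distinct}}e_ie_je_l}{q+\sum_je_j}+O(q)=f_k(\gamma_1^{(n)},\dots,\gamma_k^{(n)})+O(q),\qquad
f_k(y)=\frac{\sum_{i,j,l\text{ distinct}}y_iy_jy_l}{4k^2\sum_jy_j}.
\]
The partial derivatives of $f_k$ on $[0,1]^k\setminus\{0\}$ are bounded by $1/k$. So Lemma~\ref{lem:esc} and the tree coupling give, uniformly over distinct $u,v\notin A$ of positive degree,
\[
\E\chi_A(v)=\frac{\Gamma(d_v)}{4d_v^2}+o(1),\qquad\operatorname{Cov}(\chi_A(u),\chi_A(v))=o(1).
\]
By Lemma~\ref{lem:exp}, whp every $v\notin\sC$ has mean return time at most $C\log n$ for the unkilled walk, and so $\chi_A(v)\le e(v)\le Cq\log n$. Such vertices are therefore negligible in $\sum_vd_v^2\chi_A(v)$. As $\sum_vd_v^4=o(\|\bd\|^4)$, Chebyshev's inequality and \eqref{eq:kappa} yield
\begin{equation}\label{eq:mean}
4q^2\vol(\sC)^2\kappa_A=\sum_{v\notin A}\Gamma(d_v)+\oP(\|\bd\|^2).
\end{equation}
By (L) and $\PR(D\ge3)>0$, the sum on the right is at least $c\|\bd\|^2$.

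\emph{Fluctuations.} Suppose that the first two samples lie in one free tree and the next two in a different free tree. Then both $(Z^1,Z^2)$ and $(Z^3,Z^4)$ satisfy the event defining $\kappa_A$. Hence $\E_G\sum_{i\ne j}(x_i^A)^2(x_j^A)^2\le\kappa_A^2$, and so
\begin{equation}\label{eq:var}
\operatorname{Var}_G\Big(\sum_i(x_i^A)^2\Big)\le\E_G\sum_i(x_i^A)^4 .
\end{equation}
If all four samples lie in one free tree, then each of $Z^2,Z^3,Z^4$ meets an earlier walk outside $A$. There are six such patterns, each a star or a path. Given $Z$, an independent walk meets it outside $A$ with probability at most $M(Z):=\pi(Z[0,\zeta]\setminus A)/q$. A star thus has probability at most $\E_GM^3$. So does a path: condition on its two middle walks $Z,Z'$ and use $2M(Z)M(Z')\le M(Z)^2+M(Z')^2$. By \eqref{eq:range}, for a walk from $\bar\pi$,
\[
\E\big[\bar\pi(Z[0,\zeta]\setminus A)^3\big]\le C\Big(q^{-1}\sum_{v\notin A}\bar\pi_v^4+q^{-2}\sigma^5+q^{-3}\sigma^6\Big).
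\]
It follows that
\begin{equation}\label{eq:four}
\E_G\sum_i(x_i^A)^4=\OP\bigg(\frac{\sigma^4}{q^4}\Big(\max_{v\notin A}\frac{d_v^2}{\|\bd\|^2}+\frac\sigma q\Big)\bigg).
\end{equation}

For $A=\varnothing$, \eqref{eq:mean}--\eqref{eq:four} give the second part of \eqref{eq:goal}, and also $x_1/s\to0$. This proves (G2). For $A=A_\delta$, put $z_i=qx_i^A/\sigma$. Whp $\E_G\sum_iz_i^2\ge2c$ and $\E_G\sum_iz_i^4\le n^{-\delta}$. By \eqref{eq:var} and the inequalities of Chebyshev and Markov, $\sum_iz_i^2\ge c$ and $\max_iz_i^4\le n^{-\delta/2}$ with $\PR_G$-probability at least $1-Cn^{-\delta/2}$. In the coupling \eqref{eq:dom}, every free tree lies in a blob. This proves (G3).

\subsection{Blob masses and hitting times in case (H)}
At the root of a tree with $k$ branches, the probability of no return is $q+(1-q)\sum_{i\le k}\gamma_i^{(n)}/(2k)$. The tree coupling, with one and with two walks, therefore gives
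\begin{equation}\label{eq:e}
\E e(a)=\tfrac12\E\gamma+o(1),\qquad\operatorname{Var}e(a)\le1/d_a+C\sigma^{1/2},
\end{equation}
uniformly over vertices $a$ of positive degree.

\emph{Hitting times.} Let $I=\{a\le n^{\delta/2}:d_a\ge n^{1/4}\}$. By Lemma~\ref{lem:exp}, $I\subset\sC$ whp. By \eqref{eq:range}, a walk from $a\in I$ visits $I\setminus\{a\}$ with probability at most $Cn^{\delta/2}\sigma/q$. Moreover,
\[
n^{\delta/2}\big(n^{-1/4}+\sigma^{1/2}+n^{\delta/2}\sigma/q\big)\to0 .
\]
By \eqref{eq:e} and a union bound, whp a walk from any $a\in I$ avoids $I$ at all positive times with $\PR_G$-probability at least $\E\gamma/4$.

Let $J\le n^{\delta/2}$. The set $[J]\setminus I$ has volume $o(\|\bd\|)$. So \eqref{eq:rev} and (H) show that a walk from $\pi$ hits $[J]\cap I$ with probability at least $c\sigma J^\delta/q$. Divide an unkilled walk into rounds, each made of $m$ steps followed by an independent copy of $\zeta$ further steps. A round has mean length at most $2/q$. By (G1), it hits $[J]$ with conditional probability at least $c\sigma J^\delta/(2q)$. Wald's identity now gives (G3).

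\emph{Masses.} Fix $K$. All $\theta_a$ are positive under (H), so $[K]\subset\sC$ whp. Let $x(a)$ be the mass of the blob containing $a$. Put $y_v=\pi_ve(v)/q$, which by \eqref{eq:rev} is the probability that a walk from $\pi$ visits $v$. Starting Wilson's algorithm at $a$ shows that $\E_Gx(a)\ge y_a$. Two samples can lie in one blob only if their walks meet, so
\[
\E_Gs^2\le\sum_{v\in\sC}y_v^2\le\sum_{a\le K}y_a^2+Cq^{-2}\sum_{v>K}\bar\pi_v^2 .
\]
Let $\mathcal E$ be the event that $1,\dots,K$ lie in different blobs. It holds if the walks from these vertices are disjoint, so $\PR_G(\mathcal E^c)=\oP(1)$ by the tree coupling. By Cauchy--Schwarz, $\E_G[x(a);\mathcal E]\ge y_a-\oP(\sigma/q)$. Let $s_K^2$ be the sum of the squared masses of the blobs disjoint from $[K]$. Expanding the squares,
\begin{align*}
\E_G\Big[\sum_{a\le K}(x(a)-y_a)^2+s_K^2\,;\ \mathcal E\Big]
&\le\E_Gs^2-2\sum_{a\le K}y_a\E_G[x(a);\mathcal E]+\sum_{a\le K}y_a^2\\
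&\le\frac{\sigma^2}{q^2}\Big(C\sum_{i>K}\theta_i^2+\oP(1)\Big).
\end{align*}
By \eqref{eq:e}, $y_a=(1+\oP(1))d_a\E\gamma/(2q\vol(\sC))$. Decreasing rearrangement is a contraction in $\ell^2$. Letting $n\to\infty$ and then $K\to\infty$, we obtain
\[
\frac{2q\vol(\sC)}{\|\bd\|\,\E\gamma}\,(x_i)_{i\ge1}\longrightarrow\bth\quad\text{in $\ell^2$, in probability.}
\]
Under (H), $\sum_v\Gamma(d_v)\sim(\E\gamma)^2\|\bd\|^2$. So the second part of \eqref{eq:goal} holds, and $x_i/s\to\theta_i$. This proves (G2) and completes the proof of Proposition~\ref{prop:good}. \qed

\appendix
\section{Expansion of connected sets}\label{app:exp}
For $G(n,\lambda/n)$, estimates of this kind appear in \cite{FR,BKW}. We give a proof for general degrees, using the exponential clocks of Janson and Luczak \cite{JL}.

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
We claim that there is $\varepsilon>0$ such that whp every connected vertex set $S$ with
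\begin{equation}\label{eq:window}
C\log n\le\vol(S)\le\tfrac34(1-\xi^2)\ell_n
\end{equation}
has more than $\varepsilon\vol(S)$ boundary edges. The claim gives the bound on the other components, which have no boundary and have volume $\oP(n)$. Also, every non-empty proper subset of $\sC$ has a boundary edge. Splitting a set into connected pieces and using \eqref{eq:giant}, we see that the conductance of $\sC$ is at least $c/\log n$. Cheeger's inequality then gives the spectral gap.

To prove the claim, define $y_0$ by $1-\e^{-2y_0}=\frac34(1-\xi^2)$. For $0<y\le y_0$ we have $\e^{-y}\in(\xi,1)$, and hence $\E\e^{-y(D^*-1)}<\e^{-y}$. Thus $\E[1-\e^{-yD^*}]/(1-\e^{-2y})>1$. As $y\to0$, this ratio tends to $(1+\nu)/2>1$. By monotone convergence and compactness of $[0,y_0]$, there are $K$ and $\eta>0$ such that, for large $n$,
\begin{equation}\label{eq:drift}
\E\big[1-\e^{-(1-\eta)yD_n^*};\,D_n^*\le K\big]\ge(1+2\eta)(1-\e^{-2y}),\qquad0<y\le y_0 .
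\end{equation}

Fix a vertex $v$, a volume $k$ in the range \eqref{eq:window}, and a set $I\subset[k]$ with $|I|\le\varepsilon k$. Explore the graph, starting with the half-edges of $v$ active. At step $i$ take the first active half-edge. If $i\in I$, deactivate it without revealing its partner. Otherwise reveal its partner, deactivate both, and activate the other half-edges of the partner's vertex if that vertex is new. Suppose that $S\ni v$ is connected, has volume $k$, and has at most $\varepsilon k$ boundary edges. Then for some $I$ the exploration discovers exactly $S$, and it makes $t=(k-|I|)/2$ pairings. For small $\varepsilon$ we have $k<2t(1+\eta)$.

For fixed $v$ and $I$, realize the exploration by giving the half-edges independent exponential clocks of rate one. The partner of the current half-edge is the next other unpaired half-edge whose clock rings. The waiting times for successive pairings are independent exponentials with rates $\ell_n-1,\ell_n-3,\dots$, and we continue this sequence if the exploration stops early. Define $y\le y_0$ by $2t=\ell_n(1-\e^{-2y})$. The sum of the first $t$ waiting times has mean $(1+o(1))y$. It exceeds $(1-\eta)y$ except with probability $\e^{-ct}$.

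In that case, every vertex having a clock that rings before time $(1-\eta)y$ is discovered by the $t$-th pairing. The volume of those such vertices that have degree at most $K$ is a sum of bounded independent variables. By \eqref{eq:drift} its mean is at least $2t(1+2\eta)$. So it exceeds $2t(1+\eta)>k$, except with probability $\e^{-ct}$.

The constant $c$ does not depend on $\varepsilon$, and there are at most $(\e/\varepsilon)^{\varepsilon k}$ choices of $I$. For small $\varepsilon$, a set $S$ as above therefore exists with probability at most $2\e^{-c'k}$. Summing over $v$ and over $k\ge C\log n$ proves the claim.
\end{proof}

\section{Convergence of escape probabilities}\label{app:esc}
The argument rests on uniqueness in a distributional equation. For trees without leaves, such a uniqueness statement is in \cite{LPP}.

\begin{proof}[Proof of Lemma~\ref{lem:esc}]
Conditioning on the first step gives
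\[
\gamma^{(n)}_1\overset d=\frac{W_n}{1+W_n},\qquad W_n=\frac{2qD_n^*}{1-q}+\sum_{i=1}^{D_n^*-1}\gamma_i^{(n)},
\]
where the variables on the right are independent. So every subsequential limit $g$ solves
\begin{equation}\label{eq:rde}
g\overset d=\frac W{1+W},\qquad W=\sum_{i=1}^{D^*-1}g_i,
\end{equation}
with $g_i$ independent copies of $g$. For large $n$, $D_n^*-1$ stochastically dominates a fixed supercritical offspring law. The corresponding tree is transient with positive probability, so by Rayleigh monotonicity $g$ is not identically zero. Now $\PR(g=0)$ is a fixed point of the generating function of $D^*-1$, and it therefore equals $\xi$.

Iterating \eqref{eq:rde} $j$ times from the constant $1$ gives the probability of reaching generation $j$ before the additional neighbor of the root. These probabilities decrease to $\gamma$. Hence $\gamma$ solves \eqref{eq:rde}, and $g$ is stochastically at most $\gamma$.

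For any non-zero solution $g$, size-biasing and \eqref{eq:rde} give
\[
1-\E[\xi^D]=\E\sum_{i=1}^D\frac{g_i}{g_1+\dots+g_D}=\E D\cdot\E\frac{g_1}{g_1+g_2/(1-g_2)}=\E D\cdot\E\frac{g_1(1-g_2)}{g_1+g_2-g_1g_2}.
\]
Add the same identity with $g_1$ and $g_2$ exchanged, and use $\PR(g_1+g_2>0)=1-\xi^2$. By \eqref{eq:const}, the result is
\begin{equation}\label{eq:foster}
\E\frac{g_1g_2}{g_1+g_2-g_1g_2}=\frac{2\varkappa}{\E D}.
\end{equation}
The integrand vanishes if $g_1g_2=0$. Otherwise it equals $(g_1^{-1}+g_2^{-1}-1)^{-1}$, which is strictly increasing in each variable. Both $g$ and $\gamma$ satisfy \eqref{eq:foster}, and they are stochastically ordered. So they have the same law.
\end{proof}

\end{document}
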